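\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\epsilon}
\newcommand{\reals}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\cp}{cap}

\begin{document}
\title{Improved Bounds for Weak Epsilon-Nets\\ in the Plane and in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite planar point set has a weak $\eps$-net for convex sets of size $O(\eps^{-3/2}\log^3(1/\eps))$. This sharpens Rubin's bound $O(\eps^{-3/2-\gamma})$. In every dimension $d\ge3$ we lower the exponent itself: for any $\gamma>0$ there are weak $\eps$-nets of size $O(\eps^{-\alpha_d-\gamma})$, where $\alpha_d=\min\{d-1,\lfloor(3d+6)/4\rfloor\}$. The best known exponent thus drops from $2.558$ to $2$ in $\reals^3$, and from about $d-1/2$ to $3d/4+O(1)$ for large $d$.
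\end{abstract}

\section{Introduction}

\paragraph{Transversals and $\eps$-nets.}
Let $P$ be a set of $n$ points in $\reals^d$. A set $K$ is \emph{$\eps$-heavy} if $|K\cap P|\ge\eps n$. An \emph{$\eps$-net} for a family of sets is a point set that meets all its $\eps$-heavy members. The net is \emph{strong} if its points must come from $P$, and \emph{weak} if they may lie anywhere. By a theorem of Haussler and Welzl \cite{HW}, families of bounded VC-dimension, such as halfspaces or triangles, have strong nets of size $O(\eps^{-1}\log(1/\eps))$.

\paragraph{Weak $\eps$-nets for convex sets.}
Convex sets have infinite VC-dimension, and a strong net for them may need almost all of $P$. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that there are nevertheless weak nets whose size depends only on $\eps$ and $d$. We write $f_d(\eps)$ for the least size that suffices for every $P\subset\reals^d$. This function measures the cost of rounding a fractional transversal of convex sets to an ordinary one. It is therefore central to the $(p,q)$-theorem of Alon and Kleitman \cite{AK} and to estimates of the Hadwiger--Debrunner numbers \cite{Keller,KST}.

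\paragraph{Bounds on weak $\eps$-nets.}
The classical estimates are $f_2(\eps)=O(\eps^{-2})$ \cite{ABFK} and $f_d(\eps)=O(\eps^{-d}\log^{O(1)}(1/\eps))$ \cite{CEGGSW,MW}. Rubin \cite{Rubin2} showed that $f_2(\eps)=O(\eps^{-3/2-\gamma})$ for every $\gamma>0$, with a constant that is super-exponential in $1/\gamma$. He then proved \cite{RubinD} that $f_d(\eps)=O(\eps^{-\rho_d-\gamma})$, where $\rho_3=2.558$, $\rho_4=3.48$, and $\rho_d=(d+\sqrt{d^2-2d})/2$ for $d\ge5$. To our knowledge these are the best upper bounds so far; see \cite{BBZ,Keller}.

In the other direction, Bukh, Matou\v sek and Nivasch \cite{BMN} proved $f_d(\eps)=\Omega(\eps^{-1}\log^{d-1}(1/\eps))$. Bhore, Browne and Zheng \cite{BBZ} recently obtained polynomially superlinear lower bounds for all $d\ge3$, with exponent $3/2$ in $\reals^3$ and $\sqrt{d/2}+O(1)$ in general.

\paragraph{Our results and organization.}
We improve the upper bound in every dimension $d\ge2$. In the plane we replace the factor $\eps^{-\gamma}$ by a polylogarithm.

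\begin{theorem}\label{Thm:Plane}
For $0<\eps\le1/2$ we have
\[
f_2(\eps)=O\left(\frac1{\eps^{3/2}}\log^3\frac1\eps\right).
\]
\end{theorem}

In all other dimensions the improvement is polynomial.

\begin{theorem}\label{Thm:High}
For every fixed $d\ge3$ and $\gamma>0$ we have
\[
f_d(\eps)=O\left(\frac1{\eps^{\alpha_d+\gamma}}\right),
\qquad\text{where}\qquad
\alpha_d=\min\left\{d-1,\left\lfloor\frac{3d+6}4\right\rfloor\right\}.
\]
\end{theorem}

The exponents of $1/\eps$ compare as follows.
\begin{center}
\begin{tabular}{l|ccccccc}
$d$&3&4&5&6&7&12&$d\to\infty$\\\hline
Upper bound of \cite{RubinD}&2.558&3.48&4.437&5.450&6.459&11.478&$d-1/2-o(1)$\\
Theorem \ref{Thm:High}&2&3&4&5&6&10&$3d/4+O(1)$\\
Lower bound of \cite{BBZ}&1.5&1.5&1.5&1.5&2&2.5&$\sqrt{d/2}+O(1)$
\end{tabular}
\end{center}

Section \ref{Sec:Prelim} outlines both arguments and collects the tools. Sections \ref{Sec:Plane} and \ref{Sec:High} prove the two theorems and can be read independently. Section \ref{Sec:Conclude} lists consequences and what remains open.

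\section{Preliminaries}\label{Sec:Prelim}

\subsection{Proof outline}

\paragraph{The plane.}
We follow the strategy of Rubin \cite{Rubin2}. A recursion on vertical slabs spreads out the points of a heavy set $K$. A strong net for triangles forces these points into nearly convex position, so that short edges between them are nearly tangent to $K$. Wedges next to these edges then supply many segments that cross $K$ on a known vertical line.

We implement this strategy differently. A single weight function on the pairs of $P$ replaces the sectors and types of \cite{Rubin2}. We also observe that either a tangent wedge of $K$ is heavy, in which case $K$ is easy to pierce, or the wedge meets few classes of a simplicial partition. This makes the sampled line arrangement and the recursion on the edge density unnecessary. Simplicial partitions were first applied to weak nets by Matou\v sek and Wagner \cite{MW}.

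\paragraph{Higher dimensions.}
Here we use no recursion. By duality, it suffices to find, for a random heavy subset $A\subset P$, one point whose expected halfspace depth in $A$ is large. We count configurations of $k+1$ heavy subsets together with $s$ points in their intersection. The $s$ points determine a $k$-flat that is likely to pass through a deep point of the intersection. If that point is also deep in each of the $k+1$ subsets, then Helly's theorem within the flat gives a point that is deep in many subsets. If it is not, then the $s$ points lie in a small cap of one of the subsets, which is unlikely when $s$ exceeds $\lfloor d/2\rfloor$.

The two estimates balance at $s=\lfloor d/2\rfloor+k$, and give the exponent $s$. Suitable flats exist when $s+k\ge d+2$, which allows $s\approx3d/4$. The pairing of duality with a fractional Helly argument goes back to Alon and Kleitman \cite{AK}.

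\subsection{Geometric essentials}

The dimension is fixed, logarithms are binary, and halfspaces and triangles are closed. We write $\mu(S)=|S\cap P|/n$. We assume that $P$ is in general position: for each $1\le m\le d$, any $m+1$ of its points have affinely independent projections onto the first $m$ coordinates. This loses nothing. Indeed, take nets, inside a fixed ball, for generic perturbations tending to $P$. A subsequential limit of these nets meets the convex hull of every $\lceil\eps n\rceil$ points of $P$.

We use the following known results.
\begin{itemize}
\item[(T1)] \emph{The $\eps$-net theorem} \cite{HW}. Given a finitely supported probability measure, a family of VC-dimension at most $D$, and $0<\delta\le1$, some $O((D/\delta)\log(2D/\delta))$ points of the support meet every member of measure at least $\delta$.
\item[(T2)] \emph{Polytopes} \cite{Kup}. For $m\ge2$, the convex hulls of at most $m$ points in $\reals^d$ form a family of VC-dimension $O(m\log m)$.
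\item[(T3)] \emph{Simplicial partitions} \cite{Mat92}. There is an integer constant $C_0$ with the following property. If $t\ge2$, then any $n\ge2t^2$ points in general position in the plane can be split into classes of between $n/t^2$ and $4n/t^2$ points, so that each line meets the convex hulls of at most $C_0t$ classes.
\item[(T4)] \emph{Small halfspace cuts} \cite{CS}. For fixed $s$, halfspaces cut out $O(N^{\lfloor d/2\rfloor})$ subsets of size at most $s$ from $N$ points in general position in $\reals^d$.
\item[(T5)] \emph{Lexicographic minima} \cite[Section 8.1]{MatBook}. If $k+1$ compact convex sets in $\reals^k$ intersect, then the lexicographic minimum of their intersection is also the lexicographic minimum of the intersection of some $k$ of them.
\end{itemize}

\subsection{The depth framework}

This subsection is needed only for Theorem \ref{Thm:High}.

\paragraph{Definition.}
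For $A\subset P$ and a finite set or tuple of points $X$, put
\[
\cp_A(X):=\min\{\mu(A\cap h)\mid h\text{ is a halfspace containing }X\}.
\]
The \emph{depth} of a point $z$ in $A$ is $\dep_A(z):=\cp_A(\{z\})$.

\medskip
By the separation theorem, for each $\delta>0$ we have
\begin{equation}\label{Eq:Region}
\{z\mid\dep_A(z)\ge\delta\}=\bigcap\{\conv A'\mid A'\subset A,\ \mu(A\setminus A')<\delta\}.
\end{equation}
In particular, this region is compact and convex.

Suppose that $\eps n$ is an integer, and let $\A$ be the family of all the subsets of $P$ of size $\eps n$.

\begin{lemma}\label{Lem:Round}
Let $M\ge2$. Suppose that for every probability distribution $\nu$ on $\A$ there is a point $z$ with $\Ex_{A\sim\nu}\dep_A(z)\ge\eps/M$. Then $P$ has a weak $\eps$-net of size $O(M\log^5M)$.
\end{lemma}

\begin{proof}
The vector $(\dep_A(z))_{A\in\A}$ takes finitely many values. The minimax theorem therefore gives a finitely supported probability measure $\lambda$ on $\reals^d$ with $\Ex_{z\sim\lambda}\dep_A(z)\ge\eps/M$ for every $A\in\A$. Put $m=\lceil\log 2M\rceil$. Since depths are at most $\eps$, each $A\in\A$ satisfies
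\[
\frac1M\le2^{-m}+\sum_{j=1}^m2^{1-j}\,\lambda\{z\mid\dep_A(z)\ge2^{-j}\eps\}.
\]
Hence, for some $1\le j\le m$, the points of depth at least $2^{-j}\eps$ in $A$ have $\lambda$-measure at least $\delta_j:=2^j/(4Mm)$.

By (T1), $A$ has a strong $2^{-j}$-net $Y$ for halfspaces, of size at most $m_j=O(m2^j)$. Every halfspace containing a point of depth at least $2^{-j}\eps$ meets $Y$, so all such points lie in $\conv Y$. Thus $\conv A$ contains a polytope with at most $m_j$ vertices and $\lambda$-measure at least $\delta_j$.

By (T2), polytopes with at most $m_j$ vertices have VC-dimension $O(m^22^j)$. By (T1), those of measure at least $\delta_j$ can all be pierced by $O(Mm^4)$ points. The union of these point sets over all $j$ is the required net.
\end{proof}

The next lemma is an instance of the Clarkson--Shor technique \cite{CS}.

\begin{lemma}\label{Lem:Cap}
Fix an integer $s>\lfloor d/2\rfloor$. Let $X$ consist of $s$ independent uniform points of a nonempty set $A\subset P$. Then, for all $\theta>0$,
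\[
\Pr[\cp_A(X)\le\theta\mu(A)]=O\big(\theta^{\,s-\lfloor d/2\rfloor}\big).
\]
\end{lemma}

\begin{proof}
Denote the probability by $\rho$. We may assume that $\theta\le1/(2s)$. Draw $N=\lceil1/\theta\rceil$ independent uniform points $y_1,\dots,y_N$ of $A$, and fix a set $I$ of $s$ indices. With probability $\rho$, the points indexed by $I$ lie in a halfspace $h$ with $\mu(A\cap h)\le\theta\mu(A)$, which we choose as a function of these points. The other sample points then avoid $h$ with probability at least $(1-\theta)^{1/\theta}\ge1/4$.

The expected number of $s$-element index sets of the form $\{i\mid y_i\in h\}$ is thus at least $\frac\rho4\binom Ns$. Distinct index sets of this form give distinct halfspace cuts of $\{y_1,\dots,y_N\}$, each of size at most $s$. By (T4) there are only $O(N^{\lfloor d/2\rfloor})$ of them.
\end{proof}

\begin{lemma}\label{Lem:Hit}
Let $E$ be a flat, possibly a single point. Let $Y$ consist of at most $N$ independent uniform points of a nonempty set $B\subset P$. Then
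\[
\Pr[E\cap\conv Y\ne\emptyset]\le(d+1)N\cdot\max_{z\in E}\dep_B(z)/\mu(B).
\]
\end{lemma}

\begin{proof}
Let $\delta>\max_{z\in E}\dep_B(z)$. By (\ref{Eq:Region}) and Helly's theorem, there are at most $d+1$ sets $B'\subset B$ with $\mu(B\setminus B')<\delta$ whose convex hulls have no common point in $E$. If $\conv Y$ meets $E$, then some point of $Y$ lies outside one of these sets. This has probability at most $(d+1)N\delta/\mu(B)$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Plane}}\label{Sec:Plane}

We may assume that $\eps$ is below a sufficiently small absolute constant $\tilde\eps$, since $f_2(\eps)=O(1)$ otherwise \cite{ABFK}. Put $\ell:=\lceil2\log(1/\eps)\rceil$, and let $r$ be the least power of two that is at least $4(40\ell)^3$. With $C_1:=2C_0+1$, set
\[
\eps_0:=\frac{\eps}{20\ell},\qquad
\eps_1:=\frac{\eps_0}{2\log r},\qquad
t:=\left\lceil\sqrt{\ell/\eps}\right\rceil,\qquad
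a:=8C_1t.
\]
If $n\le\eps^{-3/2}\ell^3$, then $P$ itself is a small enough net. Otherwise, for small $\tilde\eps$, we have
\begin{equation}\label{Eq:Params}
n\ge\max\{r,2t^2\},\qquad\eps_1n\ge a,\qquad\eps_1t^2\le1,\qquad2^{-\ell}\le\eps_1/2.
\end{equation}
We build the net $Q=Q_0\cup Q_1\cup Q_2$ in three stages, and then show that it pierces every $\eps$-heavy convex set.

\subsection{Stage 0: Vertical slabs}

Cut the plane, by vertical lines avoiding $P$, into $r$ \emph{basic slabs} with at most $2n/r$ points each. Let $Q_0$ be the union of weak $(\eps_0r/2)$-nets for the point sets of these slabs. Then
\begin{equation}\label{Eq:Q0}
|Q_0|\le r\cdot f_2\left(\frac{\eps r}{40\ell}\right),
\end{equation}
and a convex set that avoids $Q_0$ has measure less than $\eps_0$ in each basic slab.

Regard the basic slabs, from left to right, as the leaves of a complete binary tree. A \emph{dyadic slab} is the union of the leaves below a node. Each point of $P$ lies in $1+\log r$ dyadic slabs. Each run of consecutive basic slabs is a union of at most $2\log r$ dyadic slabs.

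\subsection{Stage 1: Triangles}

Let $Q_1$ be a strong $(\eps_1/4a)$-net for triangles, including degenerate ones. By (T1),
\begin{equation}\label{Eq:Q1}
|Q_1|=O(t\ell/\eps_1)=O\big(\eps^{-3/2}\ell^{5/2}\log\ell\big).
\end{equation}

\subsection{Stage 2: Weighted edges}

Split $P$ into classes by (T3), with the parameter $t$. Let $P(u)$ be the class of $u$, with $u$ itself removed. For points $v,y\ne u$, let $\angle vuy$ be the convex hull of the two rays from $u$ through $v$ and through $y$. Give each ordered pair $(u,y)$ of distinct points of $P$ the weight
\begin{equation}\label{Eq:Weight}
\omega(u,y):=1+\frac{t^2}n\sum_{v\in P(u)}\frac1{\eps_1+\mu(\angle vuy)}.
\end{equation}

Fix $u$ and $v$, and sort the points $y$ in either halfplane bounded by the line $uv$ by their angle with the ray $uv$. The $i$-th of them satisfies $\mu(\angle vuy)\ge i/n$. Hence
\[
\sum_y\frac1{\eps_1+\mu(\angle vuy)}\le2\sum_{i=1}^n\frac1{\eps_1+i/n}=O(n\ell).
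\]
As $|P(u)|\le4n/t^2$, the total weight of all the pairs is $O(n^2\ell)$.

Put $\omega_0:=\eps_1^2tn^2/(64C_1)$. For each dyadic slab $\tau$ and each line $L$ bounding it, we proceed as follows. For every $u\in P\cap\tau$ and every $y\in P$ on the other side of $L$, place the weight $\omega(u,y)$ at the point $uy\cap L$. Then sweep along $L$, and add the current point to $Q_2$ whenever the weight accumulated since the last addition reaches $\omega_0$. Every interval of $L$ of weight at least $\omega_0$ now contains a point of $Q_2$. Each pair is used $O(\log r)$ times, so
\begin{equation}\label{Eq:Q2}
|Q_2|=O\left(\frac{n^2\ell\log r}{\omega_0}\right)=O\big(\eps^{-3/2}\ell^{5/2}\log^3\ell\big).
\end{equation}

\subsection{Every heavy set is pierced}

\paragraph{The setup.}
Suppose that an $\eps$-heavy convex set avoids $Q$. We may take it to be the convex hull of its points of $P$. The properties of our construction are preserved by affine maps that keep vertical lines vertical. We may therefore assume that the leftmost and rightmost vertices lie on the $x$-axis.

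Cut the polygon along this axis. Then cut the upper part vertically at a highest vertex, and the lower part at a lowest vertex. One of the four closed pieces has measure at least $\eps/4$. After reflections, it has the form
\[
K=\{(x,x')\mid x_{\min}\le x\le x_{\max},\ 0\le x'\le g(x)\},
\]
where $g$ is concave, nondecreasing and piecewise linear.

Since $K$ avoids $Q_0$ and $2(\ell+2)\eps_0\le\eps/4$, a greedy scan finds $\ell+2$ disjoint runs of basic slabs, in each of which $K$ has measure between $\eps_0$ and $2\eps_0$. Choosing a suitable dyadic slab in each run gives dyadic slabs $\tau_0,\dots,\tau_{\ell+1}$, ordered from left to right, with $\mu(K\cap\tau_j)\ge\eps_1$.

\paragraph{Definition.}
Let $g'$ be the right derivative of $g$. For $x_{\min}<x<x_{\max}$, the \emph{tangent wedge} $W(x)$ is the union of the rightward rays from $(x,g(x))$ with slopes in $[0,g'(x)]$. For $0\le j\le\ell$, let $L_j$ be the right boundary of $\tau_j$, let $x_j$ be its abscissa, and put $W_j:=W(x_j)$.

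\medskip
Since $g$ is concave and nondecreasing, $W(x)$ shrinks as $x$ grows. In particular, $W_0\supseteq\dots\supseteq W_\ell$.

\begin{proposition}\label{Prop:Wedge}
(i) If $u\in P\cap K\cap\tau_j$ and $y\in P\cap W_j$, then the segment $uy$ crosses $L_j$ inside $K$.

(ii) We have $\mu(W_\ell)\ge\eps_1/2$.
\end{proposition}

\begin{proof}
Both $u$ and $y$ lie on or above the $x$-axis, and on or below the line through $(x_j,g(x_j))$ of slope $g'(x_j)$. So does the point $uy\cap L_j$, which gives (i).

The part of $K$ to the right of $L_\ell$ is covered by $W_\ell$ and the rectangle $[x_\ell,x_{\max}]\times[0,g(x_\ell)]\subset K$. This rectangle consists of two triangles that avoid $Q_1$, so its measure is at most $\eps_1/2$. Since $\mu(K\cap\tau_{\ell+1})\ge\eps_1$, we get (ii).
\end{proof}

\begin{proposition}\label{Prop:Pairs}
Let $1\le j\le\ell$, and suppose that $\mu(W_{j-1})\le1/t$. Then there are at least $\eps_1^2n^2/(16C_1t)$ pairs $(u,v)$, with $u\in P\cap K\cap\tau_j$ and $v\in P(u)$, such that $\angle vuy\subseteq W_{j-1}$ for every $y\in W_j$.
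\end{proposition}

\begin{proof}
Let $V=P\cap K\cap\tau_j$, so that $|V|\ge\eps_1n\ge a$. Cut $\tau_j$, by vertical lines avoiding $P$, into $a$ strips with at most $2|V|/a$ points of $V$ each. Let $\xi_0<\dots<\xi_a=x_j$ be the abscissae of their boundaries. Let $c_i$ be the chord joining $(\xi_{i-1},g(\xi_{i-1}))$ to $(\xi_i,g(\xi_i))$.

The region between these chords and the $x$-axis consists of $2a$ triangles inside $K$. They avoid $Q_1$, so together they hold at most $\eps_1n/2$ points. Thus the set $U$ of those points of $V$ that lie strictly above the chords has size at least $|V|/2$. The points of $U$ in the $i$-th strip lie in $W(\xi_{i-1})$, and hence $U\subset W_{j-1}$.

A class that meets $W_{j-1}$ is either contained in it, or its convex hull meets one of the two lines bounding it. There are at most $\mu(W_{j-1})t^2\le t$ classes of the first kind, and at most $2C_0t$ of the second. By the Cauchy--Schwarz inequality, at least $|U|^2/(C_1t)$ ordered pairs in $U\times U$ lie in a common class. At most $4|U|^2/a=|U|^2/(2C_1t)$ ordered pairs lie in a common strip. Hence there are at least
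\[
\frac{|U|^2}{4C_1t}\ge\frac{\eps_1^2n^2}{16C_1t}
\]
pairs $(u,v)\in U\times U$ with $v\in P(u)$ and with $v$ in a later strip than $u$.

Consider such a pair, with $u$ in the $i$-th strip, and let $w\in W(\xi_i)$. The point $w$ is at least as high as $u$. It lies on or below the line of $c_i$, whereas $u$ lies above that line. So the slope of $uw$ is nonnegative and at most the slope of $c_i$, which is at most $g'(x_{j-1})$. Since $u\in W_{j-1}$, the whole ray from $u$ through $w$ lies in $W_{j-1}$. This applies to $w=v$ and to every $w=y\in W_j$. The claim follows because $W_{j-1}$ is convex.
\end{proof}

We now find an index $j$ for which the slab $\tau_j$ places weight at least $\omega_0$ on the interval $K\cap L_j$.

\paragraph{Case 1: $\mu(W_0)>1/t$.}
By Proposition \ref{Prop:Wedge}(i), at least $\eps_1n\cdot n/t$ pairs place their weight on $K\cap L_0$. Each has weight at least $1$, and $\eps_1n^2/t\ge\omega_0$ by (\ref{Eq:Params}).

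\paragraph{Case 2: $\mu(W_0)\le1/t$.}
We have $\mu(W_\ell)\ge\eps_1/2\ge2^{-\ell}$, so some $1\le j\le\ell$ satisfies $\mu(W_{j-1})\le2\mu(W_j)$. Let $(u,v)$ be one of the pairs of Proposition \ref{Prop:Pairs}. For each $y\in P\cap W_j$, the segment $uy$ crosses $K\cap L_j$, and
\[
\eps_1+\mu(\angle vuy)\le\eps_1+\mu(W_{j-1})\le4\mu(W_j).
\]
Summed over these $n\mu(W_j)$ points $y$, the terms of (\ref{Eq:Weight}) that belong to $(u,v)$ add up to at least $t^2/4$. The weight on $K\cap L_j$ is therefore at least
\[
\frac{\eps_1^2n^2}{16C_1t}\cdot\frac{t^2}4=\omega_0.
\]

In both cases $K$ contains a point of $Q_2$, a contradiction. Thus $Q$ is a weak $\eps$-net.

\subsection{The final recurrence}

By (\ref{Eq:Q0}), (\ref{Eq:Q1}) and (\ref{Eq:Q2}), there is an absolute constant $C$ such that, for all $\eps<\tilde\eps$,
\[
f_2(\eps)\le r f_2(\eps')+C\eps^{-3/2}\log^3(1/\eps),\qquad\text{where }\eps'=\frac{\eps r}{40\ell}.
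\]
For small $\tilde\eps$ we have $2\eps\le\eps'\le1/2$. Our choice of $r$ gives
\[
r(\eps')^{-3/2}=\eps^{-3/2}(40\ell)^{3/2}r^{-1/2}\le\eps^{-3/2}/2.
\]
Choose $C'\ge2C$ so that $f_2(\eps)\le C'\eps^{-3/2}\log^3(1/\eps)$ holds on $[\tilde\eps,1/2]$. Induction on $\lfloor\log(1/\eps)\rfloor$ extends this inequality to all smaller $\eps$. This proves Theorem \ref{Thm:Plane}. \hfill$\Box$

\section{Proof of Theorem \ref{Thm:High}}\label{Sec:High}

Rounding $\eps$ up, we may assume that $\eps n$ is an integer. We may again assume that $\eps$ is below a sufficiently small constant. Put $s:=\alpha_d$. By Lemma \ref{Lem:Round}, the theorem reduces to the following statement.

\begin{proposition}\label{Prop:Depth}
Fix $\gamma>0$. Every probability distribution $\nu$ on $\A$ satisfies
\[
G:=\max_{z\in\reals^d}\ \Ex_{A\sim\nu}\dep_A(z)=\Omega(\eps^{s+1+\gamma}),
\]
where the constant depends only on $d$ and $\gamma$.
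\end{proposition}

We distinguish three cases, and choose an integer $k$ in each:
\begin{itemize}
\item[(a)] $d\le10$ is odd. Then $s=d-1$, and we put $k=(d-1)/2$.
\item[(b)] $d\le10$ is even. Then $s=d-1$, and we put $k=d/2-1$.
\item[(c)] $d\ge11$. Then $s=\lfloor(3d+6)/4\rfloor$, and we put $k=d-s+2$.
\end{itemize}
In all three cases $1\le k\le d$ and
\begin{equation}\label{Eq:Balance}
s-\lfloor d/2\rfloor\ge k.
\end{equation}
In case (c) this holds because $\lfloor(3d+6)/4\rfloor=\lceil(d+\lfloor d/2\rfloor)/2\rceil+1$.

\subsection{Stage 0: The flats of an $s$-tuple}

Halve $P$ repeatedly by hyperplanes that are orthogonal to the first axis and avoid $P$. Stop at singletons, or after $\lceil(2d+5)\log(1/\eps)\rceil$ rounds. This gives a binary search tree whose leaves hold at most $\eps^{2d+5}n+1$ points each. The \emph{separators} of a point $p\in P$ are the $O(\log(1/\eps))$ hyperplanes on its search path.

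Recall that $m+2$ points in general position in $\reals^m$ have a unique partition into two parts with intersecting convex hulls. The unique common point of these hulls is their \emph{Radon point}.

\paragraph{Definition.}
To each tuple $X=(x_1,\dots,x_s)\in P^s$ we assign a list $\F(X)$ of flats. It always contains the single point $x_1$. If the entries of $X$ are distinct, it also contains, according to the case:
\begin{itemize}
\item[(a)] the flat $\aff(x_1,\dots,x_{k+1})$;
\item[(b)] the flats $H\cap\aff(x_1,\dots,x_{k+2})$, where $H$ is a separator of one of $x_1,\dots,x_{k+2}$;
\item[(c)] the flat $\pi^{-1}(o)$, where $\pi$ is the projection onto the first $s-2$ coordinates and $o$ is the Radon point of $\pi(x_1),\dots,\pi(x_s)$.
\end{itemize}
The tuple has enough entries for (a) and (b), since $d\ge3$ and $d\ge4$, respectively. Each list has at most $L=O(\log(1/\eps))$ flats, all of dimension at most $k$.

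\medskip
The lists are fixed in advance, yet they find deep points of any subset that is not too small. We postpone the proof of this fact to Section \ref{Subsec:Flats}.

\begin{lemma}\label{Lem:Flats}
There is a constant $0<\eta<1$, depending only on $d$, with the following property. Let $B\subset P$ satisfy $\mu(B)\ge\eps^{2d+4}$, and let $X$ be uniform in $B^s$. Then, with probability at least $\eta$, some flat of $\F(X)$ contains a point $z$ with $\dep_B(z)\ge\eta\mu(B)$.
\end{lemma}

\subsection{Stage 1: Many good configurations}

Fix a small constant $0<\sigma\le1/2$. Choose $X\in P^s$ uniformly. Independently, choose a tuple $\mathbf A=(A_0,\dots,A_k)$ of $k+1$ independent sets with distribution $\nu$. Write
\[
J:=A_0\cap\dots\cap A_k\qquad\text{and}\qquad\nu_X:=\Pr_{A\sim\nu}[X\subset A].
\]
Since $\Ex_X\nu_X=\eps^s$, Jensen's inequality gives
\begin{equation}\label{Eq:T}
T:=\Pr[X\subset J]=\Ex_{\mathbf A}\,\mu(J)^s=\Ex_X\,\nu_X^{k+1}\ge\eps^{s(k+1)}.
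\end{equation}
Call $\mathbf A$ \emph{rich} if $\mu(J)\ge\eps^{k+2}$. The other tuples contribute at most $\eps^{s(k+2)}\le T/2$ to $\Ex\,\mu(J)^s$.

For a nonempty subset $S$ of $J$, put $\kappa(S):=\min_i\cp_{A_i}(S)$. This quantity is monotone in $S$, and $\mu(S)\le\kappa(S)\le1$. For each rich $\mathbf A$, fix a nonempty set $B=B(\mathbf A)\subseteq J$ that maximizes
\[
\mu(B)\,\kappa(B)^{-\sigma}.
\]
(This choice is in the spirit of Wolff's two-ends reduction \cite{Wolff}.) Comparing $B$ with $J$ gives $\mu(B)^{1-\sigma}\ge\mu(B)\kappa(B)^{-\sigma}\ge\mu(J)$. Therefore
\begin{equation}\label{Eq:B}
\mu(B)\ge\mu(J)^{1+2\sigma}\ge\eps^{2\sigma(k+2)}\mu(J)\ge\eps^{2d+4}.
\end{equation}

\paragraph{Definition.}
The configuration $(X,\mathbf A)$ is \emph{good} if $X\subset J$ and some flat of $\F(X)$ contains a point $z$ with
\begin{equation}\label{Eq:Good}
\min_i\dep_{A_i}(z)\ge\eta^{1/\sigma}\min_i\cp_{A_i}(X).
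\end{equation}

\begin{proposition}\label{Prop:Good}
The configuration $(X,\mathbf A)$ is good with probability at least $\beta T$, where $\beta:=\frac\eta2\,\eps^{2\sigma s(k+2)}$.
\end{proposition}

\begin{proof}
Consider the event that $\mathbf A$ is rich, $X\subset B$, and some flat of $\F(X)$ contains a point $z$ with $\dep_B(z)\ge\eta\mu(B)$. Given a rich $\mathbf A$, it has probability at least $\eta\mu(B)^s$ by Lemma \ref{Lem:Flats}. By (\ref{Eq:B}), its overall probability is at least $\beta T$.

Suppose that the event occurs, and let $h$ be a halfspace containing $z$. Then $\mu(B\cap h)\ge\eta\mu(B)$, so the maximality of $B$ forces $\kappa(B\cap h)^\sigma\ge\eta\,\kappa(B)^\sigma$. For every $i$ we obtain
\[
\mu(A_i\cap h)\ge\kappa(B\cap h)\ge\eta^{1/\sigma}\kappa(B)\ge\eta^{1/\sigma}\kappa(X).
\]
This is (\ref{Eq:Good}).
\end{proof}

\subsection{Stage 2: Few configurations share a deep point}

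We apply the standard proof of the fractional Helly theorem (see \cite[Section 8.1]{MatBook}) within a flat.

\begin{proposition}\label{Prop:Helly}
Fix $X\in P^s$, a flat $F$ of dimension at most $k$, and $\delta>0$. Then
\[
\Pr_{\mathbf A}\big[X\subset J\text{ and some }z\in F\text{ has }\min_i\dep_{A_i}(z)\ge\delta\big]\le(k+1)\,\nu_X^k\,\frac G\delta.
\]
\end{proposition}

\begin{proof}
Enlarging $F$, we may assume that it has dimension $k$. Fix coordinates in it. If the event occurs, the compact convex sets $\{z\in F\mid\dep_{A_i}(z)\ge\delta\}$ intersect. By (T5), there is an index $j$ such that the $j$-th set contains the lexicographic minimum $z^*$ of the intersection of the others.

Fix $j$. The $k$ sets $A_i$ with $i\ne j$ all contain $X$ with probability $\nu_X^k$, and they determine $z^*$. Given these sets, Markov's inequality shows that $\dep_{A_j}(z^*)\ge\delta$ has probability at most $G/\delta$. Summing over $j$ proves the claim.
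\end{proof}

\subsection{Stage 3: Few configurations lie in a small cap}

We can now prove Proposition \ref{Prop:Depth}. Note that $G>0$. Put $\Lambda:=2(k+1)L/\beta$, and for $\nu_X>0$ put $\delta_X:=\Lambda G/\nu_X$. Call a configuration \emph{deep} if $X\subset J$ and some flat of $\F(X)$ contains a point of depth at least $\delta_X$ in every $A_i$. By Proposition \ref{Prop:Helly} and (\ref{Eq:T}), this has probability at most
\[
\frac{(k+1)L}{\Lambda}\,\Ex_X\,\nu_X^{k+1}=\frac{\beta T}2.
\]
By Proposition \ref{Prop:Good}, a configuration is therefore good but not deep with probability at least $\beta T/2$.

For such a configuration, (\ref{Eq:Good}) gives an index $j$ with $\eta^{1/\sigma}\cp_{A_j}(X)<\delta_X$. Equivalently,
\begin{equation}\label{Eq:Light}
\nu_X<\frac{g\,\eps}{\cp_{A_j}(X)},\qquad\text{where }g:=\frac{\Lambda G}{\eta^{1/\sigma}\eps}.
\end{equation}
Given $X$ and $A_j$, the other $k$ sets all contain $X$ with probability $\nu_X^k$. We bound $\nu_X$ by (\ref{Eq:Light}) and by $1$, and sum over $j$. Since $X\subset A_j$ has probability $\eps^s$, this yields
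\begin{equation}\label{Eq:Main}
\frac{\beta T}2\le(k+1)\,\eps^s\ \Ex\min\{1,g/\Theta\}^k.
\end{equation}
Here $\Theta=\cp_A(X')/\eps\in(0,1]$, where $A\sim\nu$ and $X'$ is uniform in $A^s$.

By Lemma \ref{Lem:Cap} and (\ref{Eq:Balance}), we have $\Pr[\Theta\le\theta]=O(\theta^k)$. If $g\le1/2$, the expectation in (\ref{Eq:Main}) is thus at most
\[
\Pr[\Theta\le g]+\sum_{i\ge0,\ 2^ig<1}2^{-ik}\Pr[\Theta\le2^{i+1}g]=O\big(g^k\log(1/g)\big)=O(g^{k-\sigma}).
\]
Together with (\ref{Eq:T}), this gives $g^{k-\sigma}=\Omega(\beta\eps^{sk})$. The same bound is trivial if $g>1/2$.

Recall that $\beta=\Omega(\eps^{O(\sigma)})$ and $\Lambda=O(\eps^{-O(\sigma)})$, where the constants in the exponents depend only on $d$. Hence $g=\Omega(\eps^{s+O(\sigma)})$, and
\[
G=\frac{\eta^{1/\sigma}\eps g}\Lambda=\Omega\big(\eps^{s+1+O(\sigma)}\big).
\]
Choosing $\sigma$ small in terms of $d$ and $\gamma$ proves Proposition \ref{Prop:Depth}. It remains to prove Lemma \ref{Lem:Flats}.

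\subsection{Proof of Lemma \ref{Lem:Flats}}\label{Subsec:Flats}

We need a Ramsey-type statement about Radon points. It is essentially a case of P\'or's theorem on unavoidable Tverberg partitions \cite{Por}, which was conjectured by Bukh, Loh and Nivasch \cite{BLN}. We give a short direct proof of this case. Like P\'or's argument, it passes to a subsequence on which ratios of determinants become degenerate.

\begin{lemma}\label{Lem:Radon}
For all $m\ge1$ and $t\ge m+2$ there is an $N$ with the following property. Every sequence of $N$ points in general position in $\reals^m$ has a subsequence $p_1,q_1,p_2,\dots,q_{t-1},p_t$ such that, for each $1\le i\le t-m-1$, the Radon partition of $p_i,\dots,p_{i+m+1}$ is into odd and even indices, and their Radon point lies in $\conv\{q_i,\dots,q_{i+m}\}$.
\end{lemma}

\begin{proof}
Identify each point $x$ with the vector $(1,x)\in\reals^{m+1}$, and write $<$ for the order of the sequence. For a set $S$ of $m+1$ elements, let $[S]$ be the absolute value of its determinant. We abbreviate $[R\cup\{x,y\}]$ to $[Rxy]$, and $[S\cup\{x\}]$ to $[Sx]$. By Ramsey's theorem, we may assume that the determinants of all increasing $(m+1)$-tuples have the same sign. Put $\xi=1/(2m+2)$.

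\medskip\noindent\emph{Step 1: Small cross-ratios.}
Fix a set $R$ of $m-1$ elements. Map every other element $x$ to the plane $\reals^{m+1}/\operatorname{span}R$, and change the sign of its image once for each element of $R$ that follows $x$. In a suitable basis, the images of $x<y$ have determinant $[Rxy]>0$. They therefore lie, in angular order, in an open halfplane. Hence there are positive numbers $w(x)$ and increasing real numbers $\phi(x)$ such that
\begin{equation}\label{Eq:Line}
[Rxy]=w(x)w(y)\big(\phi(y)-\phi(x)\big)\qquad\text{for }x<y.
\end{equation}
In particular, any $a<b<a'<b'$ outside $R$ satisfy
\begin{equation}\label{Eq:Plucker}
[Raa'][Rbb']=[Rab][Ra'b']+[Rab'][Rba'].
\end{equation}
Call $(R;a,b,a',b')$ \emph{tight} if no element of $R$ lies between $a$ and $b$, or between $a'$ and $b'$. We claim that, on a long subsequence, every tight configuration satisfies
\begin{equation}\label{Eq:Small}
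[Rab][Ra'b']\le\xi\,[Raa'][Rbb'].
\end{equation}

The \emph{pattern} of a tight configuration records how many elements of $R$ precede $a$ and how many precede $a'$. By Ramsey's theorem for $(m+3)$-tuples, we may assume that the truth of (\ref{Eq:Small}) depends only on the pattern. It then suffices to find one instance of (\ref{Eq:Small}) for each pattern.

Choose $R$ and elements $a_0<\dots<a_{2m+2}<a'_0<\dots<a'_{2m+2}$ so that all the configurations $(R;a_i,a_{i+1},a'_i,a'_{i+1})$ are tight and have the given pattern. Translate $\phi$ so that the numbers $u_i:=-\phi(a_i)$ and $v_i:=\phi(a'_i)$ are all positive. The $u_i$ decrease and the $v_i$ increase. By (\ref{Eq:Line}),
\[
\frac{[Ra_ia_{i+1}][Ra'_ia'_{i+1}]}{[Ra_ia'_i][Ra_{i+1}a'_{i+1}]}
=\frac{(u_i-u_{i+1})(v_{i+1}-v_i)}{(u_i+v_i)(u_{i+1}+v_{i+1})}
\le\frac{v_{i+1}}{u_{i+1}+v_{i+1}}-\frac{v_i}{u_i+v_i},
\]
where we used $(u_i-u_{i+1})(v_{i+1}-v_i)\le u_iv_{i+1}-u_{i+1}v_i$. The $2m+2$ right-hand sides sum to less than $1$, so one of them is at most $\xi$. This proves the claim.

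\medskip\noindent\emph{Step 2: Stable ratios.}
By (\ref{Eq:Plucker}) and (\ref{Eq:Small}), every tight configuration satisfies
\begin{equation}\label{Eq:Stable}
1-\xi\le\frac{[Rab'][Rba']}{[Raa'][Rbb']}\le1
\qquad\text{and}\qquad
\frac{[Rab][Ra'b']}{[Rab'][Rba']}\le\frac\xi{1-\xi}.
\end{equation}
Let $x<y$, and let $S$ be an $m$-element set that avoids the interval $[x,y]$ of the sequence. Move one element of $S$ without passing over $x$, $y$ or another element of $S$. By the first part of (\ref{Eq:Stable}), this changes $[Sy]/[Sx]$ by a factor of at most $(1-\xi)^{-1}$.

Let $S'$ be another $m$-element set avoiding $[x,y]$, with as many elements before $x$ as $S$ has. We can turn $S$ into $S'$ in at most $m$ such moves: first make the leftward moves in increasing order, and then the rightward moves in decreasing order. Therefore
\begin{equation}\label{Eq:Move}
\frac{[Sy]}{[Sx]}\le(1-\xi)^{-m}\,\frac{[S'y]}{[S'x]}.
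\end{equation}

\medskip\noindent\emph{Step 3: Locating the Radon point.}
Take every second element of the subsequence as $p_1,q_1,p_2,\dots$, so that unused elements remain between them. All the windows are treated alike, so consider $Z=\{p_1,\dots,p_{m+2}\}$ and $Y=\{q_1,\dots,q_{m+1}\}$. Cramer's rule gives $\sum_i(-1)^i[Z\setminus p_i]\,p_i=0$. Hence the Radon partition alternates, and the Radon point is a positive multiple of
\[
o:=\sum_{i=1}^{m+2}[Z\setminus p_i]\,p_i.
\]
We must show that $o$ has positive coordinates in the basis $Y$.

Fix $j$, and put $c_i:=[Z\setminus p_i]\cdot[(Y\setminus q_j)\cup p_i]$. By Cramer's rule again, the coefficient of $q_j$ in $o$, multiplied by $[Y]$, equals
\[
(c_j-c_{j-1}+\dots\pm c_1)+(c_{j+1}-c_{j+2}+\dots\pm c_{m+2}).
\]
It suffices to show that $c_1<\dots<c_j$ and $c_{j+1}>\dots>c_{m+2}$. Reversing the sequence preserves (\ref{Eq:Small}) and exchanges these two statements, so we prove only the first.

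Let $i<j$. Put $S=Z\setminus\{p_i,p_{i+1}\}$ and $R=Y\setminus\{q_i,q_j\}$, and let $e$ be the unused element right after $p_{i+1}$. Both $S$ and $R\cup\{e\}$ avoid $[p_i,p_{i+1}]$ and have $i-1$ elements before $p_i$. The configuration $(R;p_i,q_i,p_{i+1},e)$ is tight. So (\ref{Eq:Move}) and (\ref{Eq:Stable}) give
\[
\frac{c_i}{c_{i+1}}
=\frac{[Sp_{i+1}]}{[Sp_i]}\cdot\frac{[Rp_iq_i]}{[Rq_ip_{i+1}]}
\le(1-\xi)^{-m}\,\frac{[Rp_{i+1}e]\,[Rp_iq_i]}{[Rp_ie]\,[Rq_ip_{i+1}]}
\le\frac{\xi}{(1-\xi)^{m+1}}\le2\xi<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Flats}]
Put $t=2d+4$. Let $N$ be given by Lemma \ref{Lem:Radon}, with $m=d$ in cases (a) and (b), and with $m=s-2$ in case (c). If $|B|\le2N^2$, then the point $x_1\in\F(X)$ already has depth at least $\mu(B)/(2N^2)$. Assume therefore that $|B|>2N^2$, and also that $\eps<1/(2N^2)$.

Draw $N$ independent uniform points of $B$. Two of them share a leaf of the search tree with probability at most $\eps+1/|B|\le1/N^2$. So, with probability at least $1/2$, all of them lie in distinct leaves. In that event, sort them by the first coordinate and apply Lemma \ref{Lem:Radon}, using their projections under $\pi$ in case (c). We obtain sample points $p_1,q_1,\dots,q_{t-1},p_t$. We now describe a flat $E$, determined by $p_1,\dots,p_t$ alone, with two properties:
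\begin{enumerate}
\item $E$ meets $\conv\{q_1,\dots,q_{t-1}\}$;
\item $E$ is contained in a flat of $\F(X)$, for some $s$-tuple $X$ of distinct points among $p_1,\dots,p_t$.
\end{enumerate}

In case (a), let $E$ be the Radon point of $p_1,\dots,p_{d+2}$. It lies in the convex hull of the $k+1$ points $p_2,p_4,\dots,p_{d+1}$. We let $X$ begin with these points.

In case (b), let $z_i$ be the Radon point of $p_i,\dots,p_{i+d+1}$, for $1\le i\le d+3$. Let $H$ be the hyperplane at which the search paths of $p_{d+2}$ and $p_{d+3}$ diverge. It separates $z_1$ from $z_{d+3}$. Let $E$ be the first point of the polygonal path $z_1z_2\dots z_{d+3}$ that lies on $H$, and let $z_iz_{i+1}$ be a segment containing it. Both ends of this segment lie in $\conv\{q_1,\dots,q_{t-1}\}$. Both also lie in the simplex with the $k+2$ vertices $p_{i+1},p_{i+3},\dots,p_{i+d+1}$. This simplex has vertices on both sides of $H$, so one of its vertices is $p_{d+2}$ or $p_{d+3}$, and $H$ is a separator of that vertex. We let $X$ begin with the vertices of the simplex.

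In case (c), let $X=(p_1,\dots,p_s)$ and $E=\pi^{-1}(o)$, where $o$ is the Radon point of $\pi(p_1),\dots,\pi(p_s)$.

There are only boundedly many choices for the positions of $p_1,\dots,p_t$ and of $X$ in the original, unsorted sample. Hence, for one fixed choice of these positions, the following event has probability at least some $c=c(d)>0$: the flat $E$ is defined by the above rule, lies in a flat of $\F(X)$, and meets the convex hull of the other $N-t$ sample points. For this fixed choice, $X$ is uniform in $B^s$, and the other $N-t$ points are independent of $p_1,\dots,p_t$.

Let $\psi(X)$ be the maximum of $\dep_B(z)/\mu(B)$ over all the points $z$ in the flats of $\F(X)$. Conditioning on $p_1,\dots,p_t$ and applying Lemma \ref{Lem:Hit}, we get $c\le(d+1)N\,\Ex\,\psi(X)$. Since $\psi\le1$, it follows that $\Pr[\psi(X)\ge\eta]\ge\eta$ for every $0<\eta\le c/(2(d+1)N)$.
\end{proof}

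This completes the proof of Theorem \ref{Thm:High}. \hfill$\Box$

\section{Concluding remarks}\label{Sec:Conclude}

\begin{itemize}
\item Let $\mathrm{HD}_d(p,q)$ be the least number of points that suffices to pierce any finite family of at least $p$ compact convex sets in $\reals^d$ in which, among every $p$ members, some $q$ intersect. Keller \cite[Theorem 2]{Keller} converts weak net exponents into ranges where this number is known exactly. Combined with Theorem \ref{Thm:High}, her result gives
\[
\mathrm{HD}_d(p,q)=p-q+1\qquad\text{for }p\ge q\ge p^{1-1/\alpha_d+\gamma},
\]
for all fixed $d\ge3$ and $\gamma>0$, and all large $p$. In $\reals^3$ the range is $q\ge p^{1/2+\gamma}$.

\item We have not lowered the planar exponent $3/2$, and Rubin's conjecture \cite{Rubin2} that $f_2(\eps)$ is nearly linear in $1/\eps$ remains open. Here is a heuristic description of the obstacle. Take an extremal Szemer\'edi--Trotter configuration with about $\eps^{-3/2}$ points and lines. Suppose that it can be perturbed so that each line becomes a convex chain, and the chains through any one point have widely different curvatures. Such a point set should need about $\eps^{-3/2}$ net points, as the lifted grids of \cite{BBZ} do in $\reals^3$. We can neither construct such perturbations nor rule them out.

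\item The optimal exponent in $\reals^3$ now lies between $3/2$ and $2$. For large $d$ it lies between $\sqrt{d/2}-O(1)$ and $3d/4+O(1)$, and we do not know whether it grows linearly. Our constant $3/4$ comes from the two requirements $s+k\ge d+2$ and $s-k\ge\lfloor d/2\rfloor$. Relaxing either one by a constant fraction of $d$ would lower it.
\end{itemize}

\end{document}
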